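\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Apd}{\mathcal{A}_{\mathrm{pd}}}
\newcommand{\Asym}{\mathcal{A}_{\mathrm{sym}}}
\newcommand{\Agen}{\mathcal{A}_{\mathrm{gen}}}
\newcommand{\ms}{m_{\star}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}

\title{\textbf{Complexity of Solving Linear Systems\\ from Linear Measurements}}
\author{Claude}
\date{Autonomous unpublished manuscript}

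\begin{document}
\maketitle

\begin{abstract}
We determine how many linear functionals of a matrix $A\in\R^{d\times d}$ must be evaluated to solve $Ax=b$ with relative residual $\eps$. The functionals are arbitrary, their values are exact, and a randomized method may choose each one after seeing the previous answers. For condition number $\kappa$, the answer is $\Theta(d\min\{d,\kappa\log(1/\eps)\})$ for general and for symmetric matrices, and $\Theta(d\min\{d,\sqrt{\kappa}\log(1/\eps)\})$ for positive definite ones. This holds for all $d$, $\kappa\ge2$ and $\eps\le1/10$. Hence, on these classes, Krylov information is optimal up to a constant factor among all adaptive linear information, which answers a question of Traub and Wo\'zniakowski. As a special case, we obtain the randomized matrix-vector complexity of linear systems in every dimension. The proof replaces the Chebyshev bound for residual polynomials by a bound on the conditional probability that the matrix is almost singular.
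\end{abstract}

\section{Introduction}

We are interested in the amount of information about a matrix $A\in\R^{d\times d}$ that is needed for the following problem:
\begin{equation}\label{eq:prob}
\text{find } x\in\R^d \quad\text{such that}\quad \|Ax-b\|\;\le\;\eps\|b\|.
\end{equation}
The vector $b$ is known, and all singular values of $A$ lie in $[1,\kappa]$. We write $\Agen$ for the class of all such matrices, $\Asym$ for the symmetric ones, and $\Apd$ for the symmetric positive definite ones. In the last case, \eqref{eq:prob} asks for a point where a strongly convex quadratic function has a small gradient. We set
\[
Q:=\sqrt{\kappa}\ \text{ for }\Apd,\qquad Q:=\kappa\ \text{ for }\Asym\text{ and }\Agen .
\]

Krylov methods solve \eqref{eq:prob} with $\mathcal{O}(Q\log(1/\eps))$ matrix-vector products. A product is a rigid group of $d$ linear functionals of $A$, and many methods are more flexible. The Gauss--Seidel and Kaczmarz methods react to each single number, and sketching methods use functionals that involve all entries at once. The general model is \textit{adaptive linear information}: the method makes \textit{measurements}
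\begin{equation}\label{eq:oracle}
\la M_1,A\ra,\ \la M_2,A\ra,\ \ldots,\ \la M_m,A\ra,
\end{equation}
where each matrix $M_i$ may depend on $b$, on the previous answers, and on a random seed. Computation is free. For a class $\mathcal{A}$, let $\ms(\mathcal{A},\eps)$ be the least $m$ for which some method achieves \eqref{eq:prob} with probability at least $2/3$, for every $A\in\mathcal{A}$ and every $b$.

In their study of optimal methods for large linear systems, Traub and Wo\'zniakowski~\cite{TW} raised two questions about Krylov information. The first is whether other matrix-vector products can do better. It was answered by Chou and by Nemirovski~\cite{Chou,Nem}. The second is which information is optimal in the full model~\eqref{eq:oracle}. To our knowledge, no lower bound that grows with $\kappa$ has been published for this model. There are two obstacles. A single measurement may involve every direction, so a resisting oracle has no unexplored subspace to rotate. Also, $d$ measurements suffice to check a solution, so a bound on the size of certificates cannot exceed $d$.

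A related result is the lower bound of Berg Thomsen and Doikov~\cite{BD} for regularized quadratic functions, which builds on the work of Nemirovski. There, a rotation hides the eigenvectors, and the regularizer opens a gap between the spectrum and zero. The error of any method is a polynomial that equals one at zero, where the problem is singular. By Chebyshev's extremal inequality it cannot be very small on the spectrum. The gap is a free parameter, which is finally matched to the number of queries. Our proof has similar features: a hidden rotation, a tunable gap, and a comparison with the singular problem. In the model~\eqref{eq:oracle} there is no polynomial, and most of our work goes into this comparison.

\paragraph{Contributions}
\begin{enumerate}[label=\textbf{(\roman*)}]
\item We give a comparison principle for arbitrary adaptive measurements (Section~\ref{sec:traj}). A method that has found an accurate solution must have made almost singular matrices much less likely than they were initially.

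\item We show that $cd^2$ measurements cannot do this. For positive definite matrices, the proof uses the Brascamp--Lieb inequality on affine sections of the Wishart law (Section~\ref{sec:pd}). For symmetric indefinite matrices, it uses plurisubharmonic functions and neighborhoods of complex varieties (Section~\ref{sec:gen}).

\item We deduce the order of the complexity in all three parameters.
\begin{theorem*}
For all $d\ge1$, $\kappa\ge2$ and $0<\eps\le1/10$, and each $\mathcal{A}\in\{\Apd,\Asym,\Agen\}$,
\[
\ms(\mathcal{A},\eps)\;=\;\Theta\Bigl(d\,\min\Bigl\{d,\;Q\log\frac1\eps\Bigr\}\Bigr),
\]
with absolute constants in $\Theta(\cdot)$.
\end{theorem*}
Thus it is always optimal, up to a constant factor, either to run the Chebyshev method or to read the whole matrix.

\item We obtain tight bounds for matrix-vector methods in every dimension, for row-action methods, and for multi-pass linear sketches (Section~\ref{sec:impl}).
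\end{enumerate}

\paragraph{Related work}
Deterministic lower bounds for matrix-vector products are classical~\cite{NY,Chou,Nem}. Randomized methods were treated by Simchowitz~\cite{Sim} and by Braverman, Hazan, Simchowitz and Woodworth~\cite{BHSW}. The latter paper is the closest to our proof. It shows that a square Wishart matrix may still be almost singular after $cd$ products, because the unexplored Schur complement is again Wishart. We borrow this idea, although general measurements leave no such complement.

Derezi\'nski, Epperly and Meyer~\cite{DEM} proved that randomized methods need $\Omega(Q\log(1/\eps))$ products, with a good explicit constant. They use the block Krylov reduction of~\cite{Chewi}, in a dimension that is polynomially large in $\kappa$ and $1/\eps$. Shamir~\cite{Shamir} gave a short proof in unrestricted dimension. For indefinite systems with $\kappa$ proportional to $d$, Wu and Fang~\cite{WF} proved that $\Omega(d/(\log^2d\,\log\log d))$ products are needed. Lower bounds for products do not extend to the stronger oracle~\eqref{eq:oracle}.

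For exact solutions, Rabin~\cite{Rabin} showed that about $d^2/2$ scalar products with rows of $A$ are necessary and sufficient, and Yao~\cite{Yao} showed that minimizing a quadratic function takes $\Omega(d^2)$ function values. Approximate optimization from function values is studied in the recent papers~\cite{ZZQL,Wu,Dorn}. For a quadratic objective, such a query is the special measurement $x^\top Ax$. Lower bounds with linear measurements are also known for testing semidefiniteness~\cite{NSW} and for the number of rounds in low-rank recovery~\cite{KW}.

\paragraph{Notation}
We use $\|\cdot\|$ for the Euclidean and spectral norms, and $\la\cdot,\cdot\ra$, $\|\cdot\|_F$ for the Frobenius inner product and norm. An $n\times n'$ matrix with $n\le n'$ has singular values $\sigma_1\le\ldots\le\sigma_n$, in \textit{increasing} order. A standard complex Gaussian variable satisfies $\E|z|^2=1$. The letters $c,C$ stand for positive absolute constants that may change between formulas. Methods are Borel measurable and are defined for all sequences of answers.

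\section{Convergence of the Basic Chebyshev Method}\label{sec:upper}

We first record the upper bound and two tools for improving accuracy. Let $G$ be a real or complex matrix, and let $p(\lambda)=1-\lambda\tilde p(\lambda)$ be a polynomial of degree $N$. If $G\succ0$, set $B:=G$ and $x:=\tilde p(B)b$. In general, set $B:=GG^*$ and $x:=G^*\tilde p(B)b$. In both cases,
\begin{equation}\label{eq:poly}
\boxed{\;b-Gx\;=\;p(B)\,b,\;}
\end{equation}
and $x$ and its residual are computed by $N$ products with $G$ and at most $N$ products with $G^*$.

For $G=A$ in one of our classes, the spectrum of $B$ lies in $[1,Q^2]$. The normalized Chebyshev polynomial of this interval is bounded on it by $2e^{-2N/Q}$. A product costs $d$ measurements, and $d^2$ measurements determine $A$. Hence, for $\eps\le1/10$,
\begin{equation}\label{eq:upper}
\ms(\mathcal{A},\eps)\;\le\;C\,d\min\{d,\,Q\log(1/\eps)\}.
\end{equation}

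\begin{lemma}\label{lem:warm}
If $0\prec B\preceq LI$, then a choice of $p$ depending only on $L$ and $N$ gives
\[
\|b-Gx\|^2\;\le\;\frac{L}{(2N+1)^2}\;b^*B^{-1}b .
\]
\end{lemma}
\begin{proof}
Define $p$ by $p(Lz^2)=(-1)^NT_{2N+1}(z)/((2N+1)z)$, where $T_{2N+1}$ is the Chebyshev polynomial. Then $p(0)=1$ and $\lambda p(\lambda)^2\le L/(2N+1)^2$ on $[0,L]$. Apply~\eqref{eq:poly}.
\end{proof}

\begin{lemma}\label{lem:restart}
For $0<\eps<1$ and every integer $\ell\ge1$, we have $\ms(\mathcal{A},\eps^\ell)\le3\ell\,(\ms(\mathcal{A},\eps)+d)$.
\end{lemma}
\begin{proof}
Repeat the following step $3\ell$ times. Apply an optimal method to the current residual, measure the new residual, and keep the correction only if the residual norm has been multiplied by at most $\eps$. The number of successes dominates a binomial variable with mean $2\ell$ and variance $2\ell/3$. It is below $\ell$ with probability at most $(2\ell/3)/(\ell+1)^2\le1/6$.
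\end{proof}

By Lemma~\ref{lem:restart}, it is enough to study one budget, namely $cd^2$ measurements.

\section{Lower Bounds for Positive Definite Systems}\label{sec:pd}

\subsection{Trajectories of Adaptive Methods}\label{sec:traj}

This subsection applies over both $\R$ and $\C$. Let $G$ be a random $n\times n'$ matrix with a density on a linear space of matrices. Consider a deterministic strategy that makes $m$ adaptive measurements, linear over the chosen field. We may assume that the matrices $M_i$ are orthonormal in this space: orthogonalization does not change the information, and a redundant measurement can be replaced by a new one. The matrices consistent with the answers form an affine subspace $S$ of codimension $m$. We call it the \textit{slice}, and we write $S_0$ for the parallel linear subspace.

Given the answers, the density of $G$ is the prior density restricted to $S$ and normalized. This follows by induction from Fubini's theorem, since each new measurement is a fixed coordinate on the current slice. We denote this law by $\Prob_S$ and its expectation by $\E_S$.

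Let $\Xi=\Xi(G)$ be a positive multiple of $\sigma_1^p+\ldots+\sigma_j^p$, for some $p>0$. We say that $G$ is \textit{$(m,j,q)$-resisting}, with constant $C_0\ge1$, if
\begin{equation}\label{eq:R1}
\E\,e^{-\beta\Xi}\;\le\;(C_0/\beta)^q\qquad\text{for all }\beta\ge1,
\end{equation}
and if, for every deterministic strategy with $m$ measurements, the slice satisfies
\begin{equation}\label{eq:R2}
\E_S\,e^{-\beta\Xi}\;\ge\;(C_0\beta)^{-q}\qquad\text{for all }\beta\ge1
\end{equation}
with probability at least $3/4$. The point is that the exponent $q$ is the same in both bounds. The next statement takes the place of the Chebyshev bound.

\begin{proposition}\label{prop:compare}
Let $G$ be $(m,j,q)$-resisting, and let $b$ be an independent standard Gaussian vector. Suppose that a randomized method makes at most $m-n$ measurements and returns $x$ with $\Prob(\|Gx-b\|\le\eps)>1/2$. Then
\[
\eps\;\ge\;\tfrac18\,C_0^{-2q/j}.
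\]
\end{proposition}
\begin{proof}
We may assume that $0<\eps\le1/2$. Append $n$ measurements that reveal $Gx$. Given $b$ and the seed, the strategy is deterministic and $G$ has its prior law. Let $\mathcal{E}$ be the event that $\|Gx-b\|\le\eps$, that $\|x\|\le R$, and that \eqref{eq:R2} holds. For large $R$ we have $\Prob(\mathcal{E})\ge1/4$. This event is determined by $b$, the seed and the answers. Therefore
\[
\E[\mathbf{1}_{\mathcal{E}}\,e^{-\beta\Xi}]\;\ge\;\tfrac14(C_0\beta)^{-q}.
\]
Let $\Pi$ project onto the left singular vectors of $G$ that belong to $\sigma_1,\ldots,\sigma_j$. On $\mathcal{E}$ we have $\|\Pi b\|\le\eps+R\sigma_j$. Thus either $\|\Pi b\|\le2\eps$, or $\Xi\ge\xi$ for a number $\xi>0$ that does not depend on $\beta$. Since $b$ is independent of $G$, we have $\Prob(\|\Pi b\|\le2\eps\mid G)\le(2\eps)^j$. Hence
\[
\tfrac14(C_0\beta)^{-q}\;\le\;(2\eps)^j(C_0/\beta)^q+e^{-\beta\xi}.
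\]
Multiplying by $\beta^q$ and letting $\beta\to\infty$ gives the claim.
\end{proof}

\subsection{Main Inequalities}

Fix integers $n\ge2$ and $3\le\alpha\le50n$. Let $A$ have density proportional to $e^{-V(A)}$ on the real positive definite $n\times n$ matrices, where
\[
\boxed{\;V(A)\;:=\;\tfrac12\tr A-\alpha\log\det A.\;}
\]
The second term is our regularizer. It opens a gap of order $\alpha^2/n$ at zero. We put $\omega:=n/\alpha$.

This is the law of $XX^\top$ for a standard Gaussian $n\times n'$ matrix $X$ with $n'=n+1+2\alpha$. We use the following known facts~\cite[Appendix~A]{HMT}:
\begin{equation}\label{eq:wishart}
\E\tr A^{-1}=\frac{\omega}{2},\qquad
\Prob(\lambda_{\min}(A)\le s)\le\Bigl(\frac{e^2n's}{(2\alpha+2)^2}\Bigr)^{\alpha+1}.
\end{equation}
Also, by~\cite[Theorem~II.13]{DS}, for $u\ge0$,
\begin{equation}\label{eq:DS}
\Prob\Bigl(\max_a|\sigma_a(X)-\sqrt{n'}|>\sqrt n+u\Bigr)\le2e^{-u^2/2}.
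\end{equation}
In particular, $\E\|A\|^2\le C_1n^2$ for an absolute constant $C_1$.

Write $\|H\|_A:=\|A^{-1/2}HA^{-1/2}\|_F$. Then $\nabla V=\frac12I-\alpha A^{-1}$ and $D^2V[H,H]=\alpha\|H\|_A^2$. The density, extended by zero, is twice continuously differentiable and decays exponentially. So we may integrate by parts along any affine subspace without boundary terms.

\begin{lemma}\label{lem:BL}
Let $S$ be an affine subspace that meets the positive definite cone. For symmetric $M$,
\begin{equation}\label{eq:BL}
\Var_S\la M,A^{-1}\ra\;\le\;\tfrac1\alpha\,\E_S\|M\|_A^2 .
\end{equation}
If $M\succeq0$, then
\begin{equation}\label{eq:rev}
\E_S\la M,A^{-1}\ra^2\;\le\;\tfrac{\alpha}{\alpha-1}\,\bigl(\E_S\la M,A^{-1}\ra\bigr)^2 .
\end{equation}
\end{lemma}
\begin{proof}
For a density $e^{-V}$ with $D^2V\succ0$ on an open convex set, the Brascamp--Lieb inequality~\cite{BL,BoL} states that $\Var h\le\E\sup_{H\ne0}Dh[H]^2/D^2V[H,H]$. We apply it on $S$ to $h=\la M,A^{-1}\ra$, which has finite variance and satisfies $|Dh[H]|\le\|M\|_A\|H\|_A$. This gives~\eqref{eq:BL}. For $M\succeq0$ we have $\|M\|_A\le h$, and \eqref{eq:rev} follows.
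\end{proof}

Given $S$, let $W\subset\R^n$ be spanned by eigenvectors of $\E_SA^{-1}$ for its $\lceil n/2\rceil$ smallest eigenvalues. Let $P_W$ be the projector onto $W$, and let $\mathbb{S}_W$ be the space of symmetric matrices with range in $W$. Define
\[
R:=P_WA^{-1}P_W,\qquad \theta:=\E_S\tr R,\qquad F:=S_0\cap\mathbb{S}_W,\qquad \mathcal{K}H:=\E_S[RHR].
\]
The operator $\mathcal{K}$ acts on $\mathbb{S}_W$, and $\la H,\mathcal{K}H\ra=\E_S\|H\|_A^2$. The next lemma shows that $\mathcal{K}$ cannot concentrate on a subspace of small dimension, such as the measured one.

\begin{lemma}\label{lem:spread}
Let $S$ have codimension at most $n^2/40$, and suppose that
\begin{equation}\label{eq:typ}
\E_S\tr A^{-1}\le6\omega,\qquad \E_S\|A\|^2\le12C_1n^2 .
\end{equation}
Then, for every orthogonal projector $\Pi$ on $\mathbb{S}_W$,
\[
\tr(\Pi\mathcal{K})\le C\omega^2\frac{\sqrt{\rank\Pi}}{n},\qquad
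\E_S\|R\|_F^2\le\frac{C\omega^2}{\alpha},\qquad
c\,\omega\le\theta\le6\omega .
\]
\end{lemma}
\begin{proof}
By the choice of $W$, we have $\|\E_SR\|\le12/\alpha$, so $\|\E_SR\|_F^2\le144\,\omega^2/n$. Let $R'$ be an independent copy of $R$. Using \eqref{eq:rev} once in each variable, we get
\[
\tr\mathcal{K}^2\;\le\;\|\E_S\,R\otimes R\|_F^2\;=\;\E_S\la R,R'\ra^2\;\le\;4\|\E_SR\|_F^4 .
\]
The first claim follows by the Cauchy--Schwarz inequality. In particular, $\tr\mathcal{K}\le C\omega^2$. Summing \eqref{eq:BL} over an orthonormal basis of $\mathbb{S}_W$ gives $\E_S\|R\|_F^2\le\|\E_SR\|_F^2+\tr\mathcal{K}/\alpha$. Since $\alpha\le50n$, this is the second claim.

The bound $\theta\le6\omega$ is immediate. For the lower bound, note that $\dim F\ge n^2/8-n^2/40=n^2/10$. Let $\bar A$ be the conditional mean of $A$ given the coset $A+F$. Integration by parts on each coset gives $\E_S\la A-\bar A,\nabla V\ra=\dim F$. Since $\E_S\tr(A-\bar A)=0$ and $A-\bar A\in\mathbb{S}_W$, we obtain
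\[
\dim F\;=\;\alpha\,\E_S\la\bar A-A,R\ra\;\le\;\alpha\,\E_S\bigl[\|\bar A\|\tr R\bigr]
\;\overset{\eqref{eq:rev}}{\le}\;\alpha\bigl(\E_S\|A\|^2\bigr)^{1/2}\sqrt2\,\theta .
\]
Together with \eqref{eq:typ}, this gives $\theta\ge c\omega$.
\end{proof}

We will reach almost singular matrices by moving inside $S$ in a direction of almost rank one.

\begin{lemma}\label{lem:line}
Let $A\succ0$, $t>0$, $v\neq0$ and $a:=v^\top A^{-1}v$. Let $E$ be a symmetric matrix, and suppose that
\begin{equation}\label{eq:linecond}
\|vv^\top-E\|_A\le\frac{a}{10},\qquad|\la\nabla V(A),E\ra|\le\frac{\alpha a}{10},\qquad v^\top(A+tI)^{-1}v\le\frac{a}{100}.
\end{equation}
Under the law with density proportional to $e^{-V}$ on the line $A+\R E$, we have
\[
\Prob(\lambda_{\min}\le2t\eta)\;\ge\;e^{-C\alpha}\,\eta^{\alpha+1},\qquad0<\eta\le1 .
\]
\end{lemma}
\begin{proof}
Let $w:=A^{-1/2}v/\sqrt a$, which is a unit vector. Then $a^{-1}A^{-1/2}EA^{-1/2}=ww^\top+\Delta$ with $\|\Delta\|_F\le1/10$. Let $z_1\ge\ldots\ge z_n$ be the eigenvalues of this matrix, let $y$ be a unit eigenvector for $z_1$, and let $\zeta_i:=z_i/z_1$. The Hoffman--Wielandt inequality~\cite{Bhatia} gives $z_1\ge9/10$ and $\sum_{i\ge2}\zeta_i^2\le1/81$. We parametrize the line as $A_s:=A-sE/(az_1)$.

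The matrix $J:=A(A+tI)^{-1}$ satisfies $0\preceq J\preceq I$ and $\|J^{1/2}w\|\le1/10$. From $z_1y=(w^\top y)w+\Delta y$ we get $\|J^{1/2}y\|\le2/9$. Hence $u:=A^{-1/2}y$ satisfies
\[
\|u\|^2\;\ge\;y^\top(A+tI)^{-1}y\;=\;\frac{1-y^\top Jy}{t}\;\ge\;\frac1{2t}.
\]
Since $u^\top A_su=1-s$, it follows that $\lambda_{\min}(A_s)\le2t(1-s)$ for $s\le1$.

The set $\{s:A_s\succ0\}$ contains $[0,1)$ and lies in $(-\infty,1)$. On this set,
\[
g(s):=e^{V(A)-V(A_s)}=(1-s)^\alpha e^{(\alpha+\gamma)s}\prod_{i\ge2}\bigl[(1-s\zeta_i)e^{s\zeta_i}\bigr]^\alpha,
\qquad\gamma:=\frac{\la\nabla V(A),E\ra}{az_1},
\]
and $|\gamma|\le\alpha/9$. Each bracket is at most $1$. Therefore $\int g\le e^{2\alpha}\int_0^\infty x^\alpha e^{-\alpha x/2}dx\le e^{C\alpha}$. For $0\le s<1$, each bracket is at least $e^{-\zeta_i^2}$, so $g(s)\ge e^{-\alpha}(1-s)^\alpha$. Integration over $[1-\eta,1]$ finishes the proof.
\end{proof}

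\subsection{Complexity Lower Bound}

\begin{proposition}\label{prop:pd}
There are absolute constants $\delta,\alpha_0,C_0>0$ such that, for $\alpha_0\le\alpha\le50n$, the matrix $A$ is $(\lfloor\delta n^2\rfloor,1,\alpha+1)$-resisting with $\Xi:=\omega\lambda_{\min}(A)$.
\end{proposition}
\begin{proof}
Let $q:=\alpha+1$. By \eqref{eq:wishart}, $\Prob(\Xi\le s)\le(Cs/q)^q$. Integrating against $\beta e^{-\beta s}ds$ gives~\eqref{eq:R1}.

Let $t:=K^2\alpha^2/n$, where $K$ is a large constant chosen below. The vector field $J(A)=I-t(A+tI)^{-1}$ has divergence at least $\frac t2(\tr(A+tI)^{-1})^2$, and $\la J,\nabla V\ra\le n/2$. Integration by parts gives $\E\tr(A+tI)^{-1}\le\sqrt{n/t}=\omega/K$. By Markov's inequality, with probability at least $3/4$ the slice satisfies \eqref{eq:typ} and
\[
\E_S\tr(A+tI)^{-1}\le12\,\omega/K .
\]

Fix such a slice, with $\delta\le1/40$. Let $v$ be a standard Gaussian vector in $W$, independent of $A\sim\Prob_S$. The matrix $vv^\top-P_W$ has mean zero, and its covariance on $\mathbb{S}_W$ is twice the identity. Let $\Pi_F$ be the projector onto $F$ and set
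\[
E:=\Pi_F(vv^\top-P_W)\in S_0 .
\]
The complementary projector $\Pi_F^\perp$ on $\mathbb{S}_W$ has rank at most $\delta n^2$. Taking expectations over $v$ and $A$, and using Lemmas~\ref{lem:BL} and~\ref{lem:spread}, we find
\begin{align*}
\E\,(v^\top A^{-1}v-\theta)^2&=2\,\E_S\|R\|_F^2+\Var_S\tr R\;\le\;C\omega^2/\alpha,\\
\E\,\|vv^\top-E\|_A^2&=\E_S\|R\|_F^2+2\tr(\Pi_F^\perp\mathcal{K})\;\le\;C\omega^2(1/\alpha+\sqrt\delta\,),\\
\E\,\la\nabla V,E\ra^2&=\alpha\,\E\|E\|_A^2=2\alpha\tr(\Pi_F\mathcal{K})\;\le\;C\alpha\omega^2,\\
\E\,v^\top(A+tI)^{-1}v&\le12\,\omega/K .
\end{align*}
The third line uses integration by parts in the direction $E$. Recall that $\theta\ge c\omega$. Hence, if $\alpha_0$ and $K$ are large and $\delta$ is small, then $v^\top A^{-1}v\ge\theta/2$ and \eqref{eq:linecond} hold with probability at least $1/2$.

Fix a value of $v$ for which they hold with $\Prob_S$-probability at least $1/2$, and split $S$ into lines parallel to $E$. Lemma~\ref{lem:line} applies to lines that carry at least half of the mass. With $\eta=1/\beta$ and $2t\omega=2K^2\alpha$, it gives
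\[
\E_S\,e^{-\beta\Xi}\;\ge\;\tfrac12\,e^{-2K^2\alpha}\,e^{-C\alpha}\,\beta^{-q}.
\]
This is \eqref{eq:R2}.
\end{proof}

It remains to choose the size of the gap.

\begin{theorem}\label{thm:pd}
There are absolute constants $c,C$ such that, for $d\ge C$ and $\kappa\ge2$,
\[
\ms(\Apd,\eps)\le cd^2\quad\Longrightarrow\quad\eps\;\ge\;\exp\bigl(-C(1+d/\sqrt\kappa\,)\bigr).
\]
\end{theorem}
\begin{proof}
Let $n:=d$ be large. If $\kappa\ge260$, take $\alpha:=\max\{\alpha_0,\lceil n\sqrt{260/\kappa}\,\rceil\}\le n$. By \eqref{eq:wishart} and \eqref{eq:DS}, the spectrum of $A$ lies in $[\alpha^2/(20n),13n]$ with probability at least $0.9$. If $2\le\kappa<260$, take $\alpha:=50n$. Then, with the same probability, the spectrum lies between the two numbers $(\sqrt{n'}\pm1.5\sqrt n)^2$, whose ratio is below $2$. In both cases a known multiple of $A$ belongs to $\Apd$ and $\|A\|\le135n$ on this event. Moreover, $\alpha\le C(1+n/\sqrt\kappa)$.

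Let $b$ be standard Gaussian. By \eqref{eq:wishart}, $b^\top A^{-1}b\le20n$ with probability at least $0.95$. First apply Lemma~\ref{lem:warm} with $N:=\lfloor\delta n/8\rfloor$. When both events hold, the residual $r$ has norm at most $C$. Then run the given method with right-hand side $r$, and add its result. The final residual has norm at most $C\eps$ with probability at least $\frac23\cdot0.85>\frac12$.

For $c\le\delta/4$, we have used at most $\lfloor\delta n^2\rfloor-n$ measurements. Propositions~\ref{prop:compare} and~\ref{prop:pd} give $C\eps\ge\frac18C_0^{-2(\alpha+1)}$.
\end{proof}

\section{Lower Bounds for General Systems}\label{sec:gen}

Theorem~\ref{thm:pd} gives only $\sqrt\kappa$ for the larger classes. To obtain $\kappa$, we use an underdetermined complex system. Let $1\le j\le n/2$, and let
\[
\boxed{\;G\in\C^{n\times(n+j)}\ \text{ have independent standard complex Gaussian entries.}\;}
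\]
Here the $j$ extra columns open the gap, and $\sigma_1$ is of order $j/\sqrt n$. Measurements are complex linear. Given the slice, we have $G=G_0+X$, where $G_0\perp S_0$ is known and $X$ is standard Gaussian in $S_0$. In particular, $\E\|G_0\|_F^2=m$. We write $P$ for the projector onto $S_0$ and $P^\perp$ for its complement.

We use the following standard facts~\cite{Forrester}. The ordered eigenvalues $\lambda_a=\sigma_a^2$ of $GG^*$ have density
\begin{equation}\label{eq:LUE}
\frac{1}{Z_{n,j}}\prod_a\lambda_a^je^{-\lambda_a}\prod_{a<a'}(\lambda_{a'}-\lambda_a)^2,\qquad Z_{n,j}=\prod_{a=0}^{n-1}a!\,(a+j)! .
\end{equation}
They form a determinantal process with a symmetric kernel, so $\Var\sum_af(\lambda_a)\le\E\sum_af(\lambda_a)$ whenever $0\le f\le1$. Further, $\E\tr(GG^*)^{-1}=n/j$, and $\det GG^*$ is a product of independent Gamma variables with shapes $j+1,\ldots,j+n$. By Jensen's inequality for their reciprocals, $\E\log\det GG^*\ge\log n!\ge n\log n-n$.

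\subsection{Small Singular Values}

The first estimate is a computation in the style of Edelman~\cite{Edelman}.

\begin{lemma}\label{lem:small}
For $1\le i\le j$ and $q=i(i+j)$, we have $\displaystyle\Prob(\sigma_1^2+\ldots+\sigma_i^2\le s)\le\frac1{q!}\Bigl(\frac{2ens}{j}\Bigr)^q$.
\end{lemma}
\begin{proof}
In \eqref{eq:LUE}, use $e^{-\lambda_a}\le1$ and $(\lambda_{a'}-\lambda_a)^2\le\lambda_{a'}^2$ for $a\le i<a'$. The integral over the large eigenvalues is then at most $Z_{n-i,\,j+2i}$. By homogeneity, the integral over the small ones is $Z_{i,j}\,s^q/q!$. Finally,
\[
\frac{Z_{i,j}\,Z_{n-i,\,j+2i}}{Z_{n,j}}=\prod_{a=0}^{i-1}\frac{(n+j+a)!}{(n-i+a)!}\cdot\frac{a!}{(i+j+a)!}
\;\le\;\Bigl(\frac{(2n)^{i+j}}{(i+j)!}\Bigr)^i\;\le\;\Bigl(\frac{2en}{j}\Bigr)^q.\qedhere
\]
\end{proof}

For $t>0$, define a number and a positive operator on matrices by
\[
\nu(t):=\sum_{a=1}^n\frac{t^2}{t^2+\sigma_a^2},\qquad
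\mathcal{T}_tH:=t^4(GG^*+t^2I)^{-1}H\,(G^*G+t^2I)^{-1}.
\]
The number $\nu(t)$ is a smoothed count of the singular values below $t$, and $\mathcal{T}_t$ is a smoothed projector onto the corresponding block of $G$. We show that most of this block stays unmeasured.

\begin{lemma}\label{lem:trans}
Let $0<\delta\le1/4$, $k:=4000j\le\sqrt\delta\,n$ and $t:=k/\sqrt n$. For every deterministic strategy with $m\le\delta n^2$ measurements, with probability at least $7/8$,
\begin{equation}\label{eq:good}
\#\{a:\sigma_a\le t/2\}\ge\frac k{40},\qquad\nu(t)\le25k,\qquad\tr(P^\perp\mathcal{T}_t)\le\frac{75k^2}{\log(1/\delta)} .
\end{equation}
\end{lemma}
\begin{proof}
The function $\Phi(G):=\log\det(GG^*+t^2I)$ has bounded first and second derivatives, and
\[
\partial_z\partial_{\bar z}\,\Phi(G+zH)\big|_{z=0}\;=\;t^{-2}\la H,\mathcal{T}_tH\ra\;\ge\;0 .
\]
Let $h(s):=\E\,\Phi(G_0+e^{s/2}X)$. Circle means of a subharmonic function are convex in the logarithm of the radius, and the conditional law of $X$ is invariant under multiplication by $e^{i\varphi}$. So $h$ is convex. Gaussian integration by parts gives
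\begin{equation}\label{eq:heat}
t^2h'(0)\;=\;\E\tr(P\mathcal{T}_t).
\end{equation}
In the case of no measurements, $h'(0)=n-\E\nu(t)$. Thus, for every $t>0$,
\begin{equation}\label{eq:loop}
\E\bigl[\nu(t)(\nu(t)+j)\bigr]\;=\;\E\tr\mathcal{T}_t\;=\;t^2\bigl(n-\E\nu(t)\bigr).
\end{equation}

Return to the given strategy. We have $h(0)\ge n\log n-n$. By concavity of the logarithm,
\[
h(\log\delta)\;\le\;n\log\Bigl(\tfrac1n\E\|G_0+\sqrt\delta X\|_F^2+t^2\Bigr)\;\le\;n\log(4\delta n).
\]
Convexity gives $h'(0)\ge n\bigl(1-3/\log(1/\delta)\bigr)$. Subtracting \eqref{eq:heat} from \eqref{eq:loop}, we get $\E\tr(P^\perp\mathcal{T}_t)\le3k^2/\log(1/\delta)$.

Next, \eqref{eq:loop} and $0\le\Var\nu(s)\le\E\nu(s)$ imply, for all $s>0$,
\[
s\sqrt n-(j+1+s^2)\;\le\;\E\nu(s)\;\le\;s\sqrt n .
\]
Hence each of the last two bounds in \eqref{eq:good} fails with probability at most $1/25$. A termwise comparison shows that $\#\{a:\sigma_a\le4s\}\ge\nu(s)-\nu(4s)/8$. For $s=t/8$, the mean of this count is at least $k/16-j-1-k/128\ge k/20$. Its variance is at most its mean. So the first bound fails with probability at most $80/k\le1/50$.
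\end{proof}

\subsection{Singular Matrices in a Slice}

Let $\mathcal{Z}$ be the set of $n\times(n+j)$ matrices of rank at most $n-j$. The next lemma is deterministic. Its proof is a nonlinear version of the dimension count of Barvinok and Pataki~\cite{Barvinok,Pataki}.

\begin{lemma}\label{lem:near}
There is an absolute constant $\delta\in(0,1/4]$ such that every $G\in S$ with the properties \eqref{eq:good} satisfies $\dist_F^2(G,\mathcal{Z}\cap S)\le1000\,kt^2$.
\end{lemma}
\begin{proof}
For small $\eta>0$, choose a smooth even function $\psi$ that is nonincreasing on $[0,\infty)$, equals $(t-\sigma)^2$ on $[\eta,t-\eta]$, vanishes on $[t,\infty)$, and satisfies $\psi\le t^2$ and $|\psi'|\le2t$. Let $G'=G+H$ maximize
\[
\Psi(G'):=\sum_{a=1}^n\psi(\sigma_a(G'))-\tfrac12\|G'-G\|_F^2
\]
over $S$, and write $\sigma_a':=\sigma_a(G')$.

\textit{Step 1: the maximizer is close to $G$.}
We have $\Psi(G')\ge\Psi(G)\ge kt^2/160$. Since $\psi\le\eta^2$ on $[t-\eta,\infty)$, for small $\eta$ this gives
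\begin{equation}\label{eq:count}
\#\{a:\sigma'_a<t-\eta\}\;\ge\;k/200 .
\end{equation}
Mirsky's inequality~\cite{Bhatia} states that $\sum_a(\sigma_a'-\sigma_a)^2\le\|H\|_F^2$. Together with $\Psi(G')\ge0$, it yields
\[
\tfrac14\|H\|_F^2\;\le\;\sum_a\Bigl[\psi(\sigma_a')-\tfrac14(\sigma_a'-\sigma_a)^2\Bigr]\;\le\;t^2\,\#\{a:\sigma_a\le3t\}\;\le\;10\,t^2\nu(t).
\]
Thus $\|H\|_F^2\le1000\,kt^2$.

\textit{Step 2: the low block of $G'$ is mostly unmeasured.}
Let $U$ and $W$ be spanned by the left and right singular vectors of $G'$ with singular values at most $3t$, where $W$ includes the kernel. By Mirsky's inequality, $\dim U\le17\nu(t)+\|H\|_F^2/t^2\le Ck$, and $\dim W=\dim U+j$. Let $\Pi$ be the projector $Y\mapsto P_UYP_W$.

For a constant $\Lambda>0$, split $H=H_1+H_2$ with $\|H_1\|\le\Lambda t$ and $\rank H_2\le1000k/\Lambda^2$. Let $U_1:=U\cap\ker H_2^*$ and $W_1:=W\cap\ker H_2$. For $u\in U_1$ we have $\|G^*u\|\le(3+\Lambda)t\|u\|$. So $\|(GG^*+t^2I)^{1/2}P_{U_1}\|\le(4+\Lambda)t$, or equivalently
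\[
P_{U_1}\;\preceq\;(4+\Lambda)^2\,t^2(GG^*+t^2I)^{-1}.
\]
The same holds for $W_1$ and $G^*G$. Hence the projector $\Pi_1:Y\mapsto P_{U_1}YP_{W_1}$ satisfies $\Pi_1\preceq(4+\Lambda)^4\mathcal{T}_t$. The projector $\Pi-\Pi_1$ has rank at most $Ck^2/\Lambda^2$. Choosing first $\Lambda$ and then $\delta$, we obtain
\begin{equation}\label{eq:block}
\tr(P^\perp\Pi)\;\le\;\frac{75(4+\Lambda)^4k^2}{\log(1/\delta)}+\frac{Ck^2}{\Lambda^2}\;\le\;\frac18\Bigl(\frac k{400}\Bigr)^2 .
\end{equation}

\textit{Step 3: few singular values are intermediate.}
Suppose that the set $\mathcal{I}:=\{a:\eta<\sigma_a'<t-\eta\}$ has more than $k/400$ elements. Let $u_a,v_a$ be the singular vectors of $G'$. The matrices $Y=\sum_{a,a'\in\mathcal{I}}Y_{aa'}u_av_{a'}^*$ with Hermitian $(Y_{aa'})$ form a real space of dimension $|\mathcal{I}|^2$. Within the range of $\Pi$, the eigenvectors of $\Pi P\Pi$ with eigenvalues at least $3/4$ span a subspace of real codimension at most $8\tr(P^\perp\Pi)$. By \eqref{eq:block}, these two spaces share a matrix $Y$ with $\|Y\|_F=1$. Inverting $\Pi P\Pi$ on the second space, set $E:=P(\Pi P\Pi)^{-1}Y$. Then
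\[
E\in S_0,\qquad\Pi E=Y,\qquad\|E\|_F^2\le\tfrac43,\qquad\|E-Y\|_F^2\le\tfrac13 .
\]

Write $\widetilde M:=\bigl(\begin{smallmatrix}0&M\\M^*&0\end{smallmatrix}\bigr)$. Up to a constant, $\sum_a\psi(\sigma_a(M))$ equals $\frac12\tr\psi(\widetilde M)$. In an eigenbasis of $\widetilde{G'}$ with eigenvalues $\mu_i$, the Daleckii--Krein formula~\cite{Bhatia} gives
\[
D^2\Psi(G')[E,E]\;=\;\frac12\sum_{i,l}\frac{\psi'(\mu_i)-\psi'(\mu_l)}{\mu_i-\mu_l}\,|\widetilde E_{il}|^2-\|E\|_F^2 ,
\]
where the quotient means $\psi''(\mu_i)$ if $\mu_i=\mu_l$. For $|\mu_i|,|\mu_l|\le3t$, we have $\widetilde E_{il}=\widetilde Y_{il}$. The eigenvectors for $\pm\sigma_a'$ are $(u_a,\pm v_a)/\sqrt2$. Since $(Y_{aa'})$ is Hermitian, $\widetilde Y$ connects only intermediate eigenvalues of the same sign, and for these the quotient is $2$. So these pairs contribute $2\|Y\|_F^2=2$. For all other pairs the quotient is at most $1$ in absolute value, so they contribute at least $-\|E-Y\|_F^2$. Therefore $D^2\Psi(G')[E,E]\ge2-\frac13-\frac43>0$, which contradicts maximality.

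By \eqref{eq:count}, at least $k/400\ge j$ singular values of $G'$ are at most $\eta$. A limit point of $G'$ as $\eta\to0$ lies in $\mathcal{Z}\cap S$, within the distance found in Step~1.
\end{proof}

To pass from a neighborhood of $\mathcal{Z}\cap S$ to arbitrarily thin ones, we prove a Gaussian form of the comparison of tubes around minimal submanifolds~\cite{Gray}.

\begin{lemma}\label{lem:tube}
Let $\mathcal{Y}\subset\C^D$ be a nonempty algebraic set whose components have codimension at most $q$. Let $X$ be standard Gaussian in $\C^D$, let $\omega\ge2$ satisfy $D\le q\omega^2$, and define
\[
y(\beta):=-\log\E\exp\bigl(-\beta\omega\dist^2(X,\mathcal{Y})\bigr).
\]
Then $y(\beta)\le q\log\beta+3y(1)+4q$ for all $\beta\ge1$.
\end{lemma}
\begin{proof}
Let $\rho(x):=\dist^2(x,\mathcal{Y})$. We first show that $\Delta\rho\le4q$ in the sense of distributions on $\R^{2D}$. The function $\rho(x)-\|x\|^2$ is concave. Hence $\rho$ is twice differentiable almost everywhere, the singular part of $\Delta\rho$ is nonpositive, and it suffices to check the bound at almost every $x$.

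Let $z\in\mathcal{Y}$ be nearest to $x$, and let $l$ be the local dimension of $\mathcal{Y}$ at $z$. The tangent cone at $z$ is a complex cone of dimension $l$, see~\cite{Chirka}. The vector $x-z$ is orthogonal to it, and so lies in a complex subspace of dimension at most $D-l$. The singular points of local dimension $l$ form a set of dimension less than $l$. So the points $x$ with a singular nearest point form a semialgebraic set of real dimension less than $2D$, which is a null set.

If $z$ is regular, split $\xi=\xi_T+\xi_N$ into tangent and normal parts. Locally, $\mathcal{Y}$ consists of the points $z+\xi_T+g(\xi_T)+\mathcal{O}(\|\xi_T\|^3)$, with a holomorphic quadratic map $g$. Therefore
\[
\rho(x+\xi)\;\le\;\|x-z+\xi_N\|^2-2\operatorname{Re}\la x-z,g(\xi_T)\ra+\mathcal{O}(\|\xi\|^3),
\]
with equality at $\xi=0$. The second term is harmonic, and the first has Laplacian $4(D-l)\le4q$. This proves the claim.

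Let $\phi:=e^{-\beta\omega\rho}$, and let $\E_\beta$ be the expectation under the Gaussian law reweighted by $\phi$. Test the inequality $\Delta\rho\le4q$ against $\phi(x)e^{-\|x\|^2}$. Using $\|\nabla\rho\|^2=4\rho$ and $\E[X\cdot\nabla\phi]=2\,\E[(\|X\|^2-D)\phi]$, we get
\[
y'(\beta)\;=\;\omega\,\E_\beta\,\rho\;\le\;\frac q\beta+\frac{\E_\beta[\|X\|^2-D]}{\omega\beta^2}.
\]
The reweighted law has density at most $e^{y}$ with respect to the Gaussian one. By Jensen's inequality,
\[
\tfrac1\omega\,\E_\beta[\|X\|^2-D]\;\le\;y+\log\E\,e^{(\|X\|^2-D)/\omega}\;\le\;y+D/\omega^2\;\le\;y+q .
\]
It follows that $\bigl(e^{1/\beta}(y+q)\bigr)'\le qe^{1/\beta}/\beta\le q/\beta+2q/\beta^2$. Integrating from $1$ gives the result.
\end{proof}

\subsection{Complexity Lower Bound}

\begin{proposition}\label{prop:gen}
There are absolute constants $\delta,C_0>0$ such that, for $4000j\le\sqrt\delta\,n$, the matrix $G$ is $(\lfloor\delta n^2\rfloor,j,2j^2)$-resisting with $\Xi:=\frac nj(\sigma_1^2+\ldots+\sigma_j^2)$.
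\end{proposition}
\begin{proof}
Let $q:=2j^2$ and $\omega:=n/j$. Lemma~\ref{lem:small} gives $\Prob(\Xi\le s)\le(2es)^q/q!$, so $\E e^{-\beta\Xi}\le(2e/\beta)^q$.

Take $\delta$ from Lemma~\ref{lem:near}. By Lemma~\ref{lem:trans} and Markov's inequality, with probability at least $3/4$ the slice is such that \eqref{eq:good} has $\Prob_S$-probability at least $1/2$. Fix such a slice, and let $\mathcal{Y}:=\mathcal{Z}\cap S$. By Lemma~\ref{lem:near},
\[
\Prob_S\bigl(\omega\dist_F^2(G,\mathcal{Y})\le Cq\bigr)\;\ge\;\tfrac12 .
\]
The variety $\mathcal{Z}$ is irreducible of codimension $q$, so every component of $\mathcal{Y}$ has codimension at most $q$ in $S$, see~\cite{Harris}. Also $\dim S\le2n^2=q\omega^2$. Thus Lemma~\ref{lem:tube} applies on $S$, with origin $G_0$ and with $y(1)\le Cq$. Since $\Xi=\omega\dist_F^2(G,\mathcal{Z})\le\omega\dist_F^2(G,\mathcal{Y})$, we conclude that $\E_Se^{-\beta\Xi}\ge e^{-Cq}\beta^{-q}$.
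\end{proof}

\begin{theorem}\label{thm:sym}
There are absolute constants $c,C$ such that, for $d\ge C$ and $\kappa\ge2$,
\[
\ms(\Asym,\eps)\le cd^2\quad\Longrightarrow\quad\eps\;\ge\;\exp\bigl(-C(1+d/\kappa)\bigr).
\]
\end{theorem}
\begin{proof}
For bounded $\kappa$ this follows from Theorem~\ref{thm:pd}. So let $\kappa$ and $d$ be large, and set
\[
n:=\lfloor d/6\rfloor,\qquad j:=\lceil200n/\kappa\rceil,\qquad\tau:=j/(10\sqrt n).
\]
Then $4000j\le\sqrt\delta\,n$. With probability at least $0.9$, all singular values of $G$ lie in $[\tau,5\sqrt n]$. This follows from Lemma~\ref{lem:small} with $i=1$, and from \eqref{eq:DS} applied to the real and imaginary parts. Consider
\[
\widehat A:=\frac2\tau\begin{pmatrix}\tau I&G^*\\G&0\end{pmatrix}.
\]
Its eigenvalues are $2$ and $1\pm\sqrt{1+4\sigma_a^2/\tau^2}$. On the event above, their absolute values lie in $[1,200n/j]\subset[1,\kappa]$. View $\widehat A$ as a real symmetric matrix of size $2(2n+j)\le d$, and pad it with an identity block to get $A\in\Asym$. Any measurement of $A$ is a constant plus the real part of one complex measurement of $G$. Given $r\in\C^n$, run the method with right-hand side $(0,r)$. The second block row provides a vector $x$ with $\|Gx-r\|\le\eps\|r\|$.

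Now argue as in Theorem~\ref{thm:pd}. For a standard Gaussian $b$, we have $b^*(GG^*)^{-1}b\le20n$ with probability at least $0.95$. Lemma~\ref{lem:warm} with $N:=\lfloor\delta n/8\rfloor$ then gives a residual of norm at most $C$. This costs at most $3Nn$ measurements, because $G^*u$ is determined by $u^*G$. The given method reduces the residual to $C\eps$, with overall probability above $1/2$. For small $c$, Propositions~\ref{prop:compare} and~\ref{prop:gen} give $C\eps\ge\frac18C_0^{-4j}$.
\end{proof}

The following simple bound absorbs the term $d$ in Lemma~\ref{lem:restart}.

\begin{lemma}\label{lem:lin}
For all $d\ge1$, $\kappa\ge2$ and $\eps\le1/10$, we have $\ms(\Apd,\eps)\ge cd$.
\end{lemma}
\begin{proof}
For $b\neq0$, no vector solves \eqref{eq:prob} for both $I$ and $2I$. So $\ms\ge1$, and we may assume that $d$ is large. Let $b=e_1$ and $A=\frac32I+\frac12(e_1u^\top+ue_1^\top)$, where $\sqrt{2d}\,u$ is standard Gaussian in $e_1^\perp$. With probability $1-o(1)$ we have $\|u\|\le1$, so that $A\in\Apd$ and $e_1^\top A^{-1}e_1\ge2/3$. If $x=x_1e_1+x'$, with $x'\perp e_1$, satisfies \eqref{eq:prob}, then $x_1\ge1/2$ and $\|3x'+x_1u\|\le1/5$. Thus $x$ determines $u$ within distance $2/5$. After at most $d/4$ measurements, $u$ is still Gaussian in at least $3d/4-1$ dimensions, with variance $1/(2d)$ in each. Every ball of radius $2/5$ then has conditional probability $o(1)$.
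\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm:main}
There are absolute constants $c,C$ such that, for all $d\ge1$, $\kappa\ge2$, $0<\eps\le1/10$ and $\mathcal{A}\in\{\Apd,\Asym,\Agen\}$,
\[
\boxed{\;c\,d\min\Bigl\{d,\,Q\log\frac1\eps\Bigr\}\;\le\;\ms(\mathcal{A},\eps)\;\le\;C\,d\min\Bigl\{d,\,Q\log\frac1\eps\Bigr\}.\;}
\]
\end{theorem}
\begin{proof}
The upper bound is \eqref{eq:upper}. For the lower bound, Lemma~\ref{lem:lin} lets us assume that $d$ is large. Let $c_2$ and $C_2\ge1$ be constants valid in both Theorems~\ref{thm:pd} and~\ref{thm:sym}. The latter also applies to $\Agen\supset\Asym$. Put $m:=\ms(\mathcal{A},\eps)$ and
\[
\ell:=\Bigl\lfloor\frac{c_2d^2}{3(m+d)}\Bigr\rfloor .
\]
If $\ell<2C_2$, then $m+d\ge cd^2$. Otherwise, Lemma~\ref{lem:restart} gives $\ms(\mathcal{A},\eps^\ell)\le c_2d^2$, and so $\ell\log(1/\eps)\le C_2+C_2d/Q$. Since $C_2\le\frac12\ell\log(1/\eps)$, this implies $m+d\ge c\,dQ\log(1/\eps)$. In both cases, it remains to use the bound $m+d\le Cm$ from Lemma~\ref{lem:lin}.
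\end{proof}

\subsection{Implications for Specific Classes of Methods}\label{sec:impl}

Throughout this subsection, $\kappa\ge2$ and $\eps\le1/10$.

\paragraph{Matrix-Vector Methods}
A product with $A$ or $A^\top$ consists of $d$ measurements, and $d$ products reveal $A$. So the randomized matrix-vector complexity of \eqref{eq:prob} is
\[
\Theta\bigl(\min\{d,\;Q\log(1/\eps)\}\bigr)
\]
in every dimension. At the price of a worse constant, this removes the dimension requirements of~\cite{DEM,Shamir}. It also removes the logarithmic losses of~\cite{BHSW,WF} for the residual criterion when $Q$ is of order $d$.

\paragraph{Row-Action Methods}
A scalar product of a row of $A$ with a chosen vector is one measurement. In this model of Rabin~\cite{Rabin}, Theorem~\ref{thm:main} shows that $\Omega(d^2)$ queries are needed already for $\eps=1/10$ and $\kappa=d$, even with randomization. The same holds for bilinear queries $u^\top Av$.

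\paragraph{Linear Sketches}
Suppose that a method makes $r$ passes over a stream of updates to $A$. In each pass it maintains $s$ exact linear functionals, chosen from the results of earlier passes. Then
\[
rs\;=\;\Omega\bigl(d\min\{d,\,Q\log(1/\eps)\}\bigr).
\]
With sketches of size $\mathcal{O}(d)$, the Chebyshev method therefore uses the optimal order of passes whenever $Q\log(1/\eps)\le d$.

\section{Discussion}

On the three classes considered here, neither randomization nor a free choice of linear functionals saves more than a constant factor over matrix-vector products. The reason is the one behind the Chebyshev bound: a method cannot be accurate on matrices with a small gap unless it has ruled out the singular matrices next to them.

Our constants are very small, so we do not identify the exactly optimal information, and we do not treat the limit $\kappa\to1$. The bounds concern dense matrices and count measurements, not arithmetic operations. The class of nonsymmetric matrices $I-B$ with $\|B\|\le\rho<1$ is a natural next case, since our indefinite instances do not belong to it.

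\end{document}
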